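\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\e}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\AAA}{\mathcal A}
\newcommand{\YY}{\mathcal Y}
\newcommand{\q}{\mathbf q}

\begin{document}

\title{Blow-up faster than iterated exponentials for the focusing energy-critical heat equation in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct solutions of $u_t=\Delta u+u^3$ in $\R^4$, with smooth compactly supported data, which stay bounded in $\dot H^1$ and blow up at a finite time $T$ faster than any prescribed iterate of the exponential function of $1/(T-t)$. We also construct global solutions which grow faster than any prescribed iterate of the exponential function of $t$. Both are bubble trees of arbitrary depth, which are known not to exist in the radial class. The mechanism is that three collinear bubbles, placed in the core of a bubble of the opposite sign, collapse onto each other exponentially fast, while the middle one can host the next triple. The proof combines energy estimates for one bubble at a time with Duhamel's formula and a degree argument.
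\end{abstract}

{\small\noindent\textbf{Keywords:} Nonlinear heat equation, Type II blow-up, bubble trees, blow-up rate. \textbf{AMS Classification:} 35K58, 35B44, 35B33, 35B40.}

\tableofcontents

\section{Introduction}

This paper concerns the speed at which real-valued solutions of the four-dimensional energy-critical problem
\begin{equation}\label{CP}
u_t=\Delta u+u^3,\qquad u(0,x)=u_0(x),\qquad x\in\R^4,
\end{equation}
can concentrate. The flow decreases the energy,
\begin{equation}\label{diss}
E(u)=\int e(u)\,dx,\qquad e(u)=\tfrac12|\nabla u|^2-\tfrac14u^4,\qquad \frac{d}{dt}E(u(t))=-\int u_t^2\,dx .
\end{equation}
The scaling $u\mapsto\la^{-1}u(t/\la^2,x/\la)$ preserves the equation, the energy and the $\dot H^1$ norm. The positive static solutions are the \emph{bubbles}
\[
W_{\la,\xi}(x)=\frac{8\la}{8\la^2+|x-\xi|^2},\qquad W=W_{1,0}.
\]

Gustafson and Roxanas \cite{GR} proved that a solution which starts below $W$, in energy and in $\dot H^1$ norm, is global and decays. Above this threshold a bubble may shrink to a point while the $\dot H^1$ norm stays bounded. For such Type II blow-up, Filippas, Herrero and Vel\'azquez \cite{FHV} predicted the rates
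\begin{equation}\label{FHV}
\|u(t)\|_{L^\infty}\sim (T-t)^{-l}\,|\log(T-t)|^{\frac{2l}{2l-1}},\qquad l=1,2,\dots
\end{equation}
For global positive solutions with rapidly decaying data, Fila and King \cite{FK} predicted growth like $\log t$. Both predictions concern radial solutions. In that class T.~Kim \cite{Kim} recently proved that an $\dot H^1$-bounded solution forms at most one bubble.

We show that without radial symmetry the rates need not be polynomial, nor bounded by any tower of exponentials of fixed height. Write $\exp_0(s)=s$ and $\exp_{i+1}(s)=e^{\exp_i(s)}$. Given positive functions $\la_j,\nu_j,d_j$ of time, define the \emph{triple}
\[
U_j=W_{\la_j,0}+W_{\nu_j,\,d_je_1}+W_{\nu_j,\,-d_je_1}.
\]

\begin{theorem}\label{thmB}
Let $k\ge1$ be an integer and $\theta\in(0,1)$. There is $u_0\in C_c^\infty(\R^4)$ whose solution blows up at a time $T<\infty$, is bounded in $\dot H^1$, and satisfies, for every $N$,
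\begin{equation}\label{rateB}
\|u(t)\|_{L^\infty}\ \ge\ \exp_{k-1}\big((T-t)^{-N}\big)\qquad\text{for all $t$ close enough to $T$}.
\end{equation}
More precisely, there are continuous positive functions $\la_0$ and $\la_j,\nu_j,d_j$, $1\le j\le k$, such that $\la_0(t)=o(\sqrt{T-t})$ and
\begin{equation}\label{decB}
\sup_{0\le t<T}\Big\|u(t)-W_{\la_0,0}-\sum_{j=1}^k(-1)^jU_j\Big\|_{\dot H^1}\le\theta .
\end{equation}
For $1\le j\le k$ and $t$ close to $T$, the three ratios
\begin{equation}\label{ratios}
\frac{64\,\la_j\la_{j-1}}{7\,d_j^2},\qquad \frac{16\,\nu_j\la_{j-1}}{d_j^2},\qquad \frac{\log(1/d_j)}{\frac{45}{32}\int_0^t\la_{j-1}^{-2}\,ds}
\end{equation}
lie in $[1-\theta,1+\theta]$.
\end{theorem}

The same mechanism operates in infinite time.

\begin{theorem}\label{thmG}
Let $k\ge1$ be an integer and $\theta\in(0,1)$. There is $u_0\in C_c^\infty(\R^4)$ whose solution is global, is bounded in $\dot H^1$, and satisfies
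\[
\|u(t)\|_{L^\infty}\ \ge\ \exp_{k-1}(t)\qquad\text{for all large $t$}.
\]
More precisely,
\begin{equation}\label{decG}
\sup_{t\ge0}\Big\|u(t)-\sum_{j=1}^k(-1)^jU_j\Big\|_{\dot H^1}\le\theta,
\end{equation}
where $d_1$ stays between two positive constants, and $\la_1,\nu_1$ are comparable to $(1+t)^{-2}$. For $2\le j\le k$ and large $t$, the ratios \eqref{ratios} lie in $[1-\theta,1+\theta]$.
\end{theorem}

In Theorem \ref{thmB}, all $3k+1$ bubbles concentrate at the origin at the same time. Already for $k=1$ the blow-up is faster than every power of $1/(T-t)$, so the list \eqref{FHV} does not cover non-radial solutions. The one-bubble theorem of \cite{Kim} also fails for such solutions, both in finite and in infinite time. Since the data are smooth and compactly supported, none of this is caused by low regularity or by slow spatial decay.

Here is the formal reason for the result. A small bubble in an ambient field $H$, which varies on a length scale $d\gg\la$, obeys
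\[
4\log(d/\la)\,\la'\approx H(\xi),\qquad \xi'\approx12\,\la\nabla H(\xi),
\]
and itself creates the field $8\la/|x-\xi|^2$. Put a positive triple in a constant field $-\phi<0$. The scales equilibrate quickly, and $H$ vanishes at all three centres when
\[
\la=\tfrac7{64}\phi d^2,\qquad \nu=\tfrac1{16}\phi d^2 .
\]
The attraction between the bubbles then gives $d'=-\frac{45}{32}\phi^2d$. This law is linear in $d$, a feature of dimension four. If the field $-\phi$ is the core of a larger negative bubble, then $\phi$ is the inverse of that bubble's scale, and the triple is exponentially small compared with it. The middle bubble of the triple does not move, so the construction can be repeated inside it.

The proof is organized as follows. Section \ref{tools} collects the tools. In Section \ref{trap} we choose a finite-dimensional family of data and define a trapped regime. We then study trapped solutions whose unstable coordinates vanish at some final time. Section \ref{single} treats each bubble separately, by a localized energy. No spectral theory for multi-bubble configurations is needed. In Section \ref{triple} we recover the interactions from Duhamel's formula and justify the two laws above. This shows that such solutions stay strictly inside the trapped regime. Section \ref{final} concludes with a degree argument.

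We now place the result in the literature; see \cite{QS} for background. In $\R^4$, the rate $l=1$ in \eqref{FHV} was realized by Schweyer \cite{Sc}, and at several separate points by del Pino, Musso, Wei and Zhou \cite{DMWZ}. A further rate was obtained in \cite{LSW}. The growth rate $\log t$ was realized by Wei, Zhang and Zhou \cite{WZZ}. Aryan \cite{A1,A2} proved that $\dot H^1$-bounded solutions decompose into bubbles, which leaves open how many there are and how fast they shrink. For the critical equation in dimensions $n\ge7$, infinite-time towers were constructed in \cite{DMW}, and classification results were proved in \cite{CMR,KM1,KM2,WW}. For radial solutions in dimension six see \cite{JK}. Finite-time bubble trees are known for wave maps; see the account in \cite[Section 1.3]{Kim}. We know of no earlier finite-time blow-up for the energy-critical heat equation, in any dimension, that is faster than every power.

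Several ingredients come from earlier work. Reduced systems in which the scales of bubbles interact through the Green function appear in \cite{CDM,KM2}. Correcting the scale by a projection of the error on a truncated resonance is a device of \cite{RS,Sc}; a related functional is used in \cite{Kim}. We track centres by a localized energy identity, as is customary for Ginzburg--Landau vortices \cite{BOS}. The topological selection of unstable parameters goes back to \cite{BK,MZ}.

\begin{remark}\rm
Our solutions change sign and are found by tuning finitely many parameters. We make no claim of stability. We do not determine the exact rate of $\la_0$ in Theorem \ref{thmB}. The energy of the data grows with $k$, and we do not know whether a bound on the $\dot H^1$ norm forces an upper bound on the rate by some finite iterate of the exponential.
\end{remark}

\section{Analytical tools}\label{tools}

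We write $\|\cdot\|_r$ for the $L^r$ norm and $\|\cdot\|$ for the $\dot H^1$ norm. Fix a smooth, radial, nonincreasing function $\chi$, equal to $1$ on $B_1$ and supported in $B_{6/5}$, and put $\chi_r=\chi(\cdot/r)$. Let $K_t$ be the heat kernel, and
\[
\Gamma(x)=\frac1{4\pi^2|x|^2},\qquad \kappa=\int W^3=32\pi^2=12E(W),\qquad\text{so that}\quad \kappa\Gamma(x)=\frac8{|x|^2}.
\]

\subsection{Local estimates}

For $u_0\in C_c^\infty$, problem \eqref{CP} has a unique smooth maximal solution. It is continuous in time with values in $H^1\cap L^1\cap L^\infty$, depends continuously on the data, and persists as long as it is bounded \cite{QS}. For $\Phi\in C_c^\infty(\R^4)$, two integrations by parts give
\begin{equation}\label{stress}
\frac d{dt}\int e(u)\Phi=-\int u_t^2\Phi+\int\big(D^2\Phi(\nabla u,\nabla u)-e(u)\Delta\Phi\big).
\end{equation}
We use interior estimates for the linear heat equation freely, together with the following standard criterion; compare \cite[Section 5]{GR}.

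\begin{lemma}[Small-norm regularity]\label{reg}
There is $\sigma_0>0$ with the following property. Let $\sigma\le\sigma_0$, and let $\|u(s)\|_{L^4(B_r(x))}\le\sigma$ for all $s\in[t-r^2,t]$ with $s\ge0$. If $t<r^2$, assume also that $|u_0|\le\sigma/r$ on $B_r(x)$. Then $|u(t)|\lesssim\sigma/r$ on $B_{r/2}(x)$.
\end{lemma}

\begin{proof}
Scale to $r=1$. Multiply the equation by $u^3$, and then by $u^5$, with cut-offs. Sobolev's inequality absorbs the potential $u^2$, which is small in $L^\infty_tL^2_x$. The first step bounds $u$ in $L^6_{t,x}$ and the second in $L^\infty_tL^6_x$, on smaller cylinders. The potential is then subcritical, and the linear local boundedness estimate applies.
\end{proof}

\subsection{The linearized operator}

To a bubble $W_{\la,\xi}$ we attach
\[
y=x-\xi,\qquad \rho=(\la^2+|y|^2)^{1/2},\qquad Z=\partial_\la W_{\la,\xi},\qquad L=\Delta+3W_{\la,\xi}^2 .
\]
Then $LZ=0$, and
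\begin{equation}\label{Z}
|Z|\lesssim\rho^{-2},\qquad|\nabla Z|\lesssim\rho^{-3},\qquad|\partial_\la Z|\lesssim\la\rho^{-4},\qquad Z=\kappa\Gamma(y)+O(\la^2|y|^{-4}).
\end{equation}
The last expansion may be differentiated in $y$.

We recall two classical facts for $\la=1$, $\xi=0$ (see \cite{Rey,DM}). The kernel of $L$ in $\dot H^1$ is spanned by $Z$ and $\partial_1W,\dots,\partial_4W$. The operator $L$ has exactly one positive eigenvalue $\mu$, with a radial, exponentially decaying eigenfunction $Y$, and $\langle-Lg,g\rangle\ge0$ if $\int gY=0$.

Fix a nonzero radial function $\zeta_0\ge0$ in $C_c^\infty(\{1<|y|<2\})$, and put $\zeta_i=y_i\zeta_0$ for $1\le i\le4$. The matrix pairing $\zeta_0,\dots,\zeta_4$ with the kernel is diagonal and invertible. We call $g$ \emph{orthogonal} if $\int g\,\zeta_i(y/\la)\,dx=0$ for $0\le i\le4$.

\begin{lemma}\label{lin}
Let $g\in\dot H^1$ be orthogonal. Then
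\begin{align}
\|\rho^{-s}g\|&\lesssim\|\rho^{-s}Lg\|_{\dot H^{-1}},\qquad s=0,\ \tfrac12,\label{inv}\\
\langle-Lg,g\rangle&\ge c\|g\|^2-C\Big(\la^{-3}\int g\,Y(y/\la)\,dx\Big)^2.\label{coer}
\end{align}
\end{lemma}

\begin{proof}
Scale to $\la=1$ and put $h=\rho^{-s}g$. We have $\langle-\Delta g,\rho^{-s}h\rangle=\|h\|^2-\int|\nabla\log\rho^s|^2h^2$. By Hardy's inequality this is at least $(1-s^2)\|h\|^2$. Hence
\[
\|h\|\lesssim\|\rho^{-s}Lg\|_{\dot H^{-1}}+\|Wh\|_2 .
\]
The map $h\mapsto Wh$ is compact from $\dot H^1$ to $L^2$. So if \eqref{inv} failed, there would be an orthogonal $g\ne0$ with $Lg=0$ and $\rho^{-s}g\in\dot H^1$. Then $W^2g\in L^{4/3}$, and Liouville's theorem gives $g=3\Gamma*(W^2g)\in\dot H^1$. Thus $g$ is in the kernel, a contradiction.

For \eqref{coer}, note that $\langle-Lg,g\rangle$ is a compact perturbation of $\|g\|^2$. It is nonnegative on $\{\int gY=0\}$, where it vanishes only on the kernel. It is therefore coercive on the orthogonal functions in that hyperplane, which implies \eqref{coer}.
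\end{proof}

We fix two radial functions $\tilde Y,\YY\in C_c^\infty(\R^4\setminus\{0\})$. The first is so close to $Y$ in $\dot H^{-1}$ that \eqref{coer} also holds with $\tilde Y$ in place of $Y$. The second satisfies
\begin{equation}\label{YY}
\int\YY\zeta_0=0,\qquad\int\YY\tilde Y=1,\qquad\langle-L\YY,\YY\rangle<0 .
\end{equation}
To obtain it, approximate a suitable combination of $Y$ and $Z$ in $\dot H^1$.

\subsection{Modulation}

Let $\iota=\pm1$. Suppose that $\iota u$ is close to a bubble $W_{\bar\la,\bar\xi}$ in $L^4$ of the annulus $\bar\la/2<|x-\bar\xi|<3\bar\la$. By the implicit function theorem there are unique nearby parameters $(\la,\xi)$ for which $\iota u-W_{\la,\xi}$ is orthogonal. They depend continuously on $u$ and are $C^1$ in time along a solution. Differentiating the orthogonality conditions gives
\begin{equation}\label{mod}
|\la'|+|\xi'|\lesssim\min\Big\{\|u_t\|_{L^2(B_{2\la}(\xi))},\ \la^{-1}\|\iota u-W_{\la,\xi}\|_{L^4(\la<|y|<2\la)}\Big\}.
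\end{equation}
For the second bound one uses the equation and moves the Laplacian onto $\zeta_i$. The \emph{unstable coordinate} of the bubble is
\[
a=\la^{-3}\int(\iota u-W_{\la,\xi})\,\tilde Y(y/\la)\,dx .
\]
All these test functions vanish near the centre. They therefore do not see much smaller bubbles located there.

\section{Trapped solutions}\label{trap}

We treat the two theorems together, as \emph{case (B)} for blow-up and \emph{case (G)} for global solutions. Fix $k$ and $\theta$, and put $\eta=10^{-4}\theta$. The small parameter is $\e>0$. Constants may depend on $k$ and $\eta$, but not on $\e$. The symbol $o(1)$ denotes a quantity which tends to zero with $\e$, uniformly in all other parameters.

All solutions are even in $x_1$ and radial in $(x_2,x_3,x_4)$. Bubbles are indexed by $b$, with scale $\la_b$, centre $\xi_b$ and profile $W_b=W_{\la_b,\xi_b}$. For $1\le j\le k$, \emph{level $j$} consists of the three bubbles of $U_j$, with sign $\iota_b=(-1)^j$. In case (B) there is also a level $0$, consisting of the positive bubble $W_{\la_0,0}$. Let $j_0$ be the first level, so $j_0=0$ in case (B) and $j_0=1$ in case (G). The strength of the field acting on level $j$ is
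\[
\phi_j=1/\la_{j-1}\quad(j>j_0),\qquad\qquad\phi_1(t)=\e\,(e^{t\Delta}\chi)(0)\quad\text{in case (G)}.
\]
In case (G), $\phi_1$ is comparable to $\e(1+t)^{-2}$, and $|\phi_1'|\lesssim\phi_1/(1+t)$. We put
\[
\delta_j=\phi_jd_j\quad(j\ge1),\qquad\delta_0=\min(\e,\la_0).
\]
The \emph{size} of a bubble is $\al_b=\delta_j$ at level $j\ge1$, and $\al_b=\e$ at level $0$. Finally, let
\[
M=\begin{pmatrix}0&16\\8&2\end{pmatrix},\qquad p^*=\begin{pmatrix}7/64\\1/16\end{pmatrix},\qquad\text{so that}\quad Mp^*=\begin{pmatrix}1\\1\end{pmatrix}.
\]
The eigenvalues $m_\pm=1\pm\sqrt{129}$ of $M$ have opposite signs. With unit eigenvectors $v_\pm$, define $\beta_j^\pm$ by
\[
p_j:=\frac{1}{\phi_jd_j^2}\begin{pmatrix}\la_j\\ \nu_j\end{pmatrix}=p^*+\beta_j^+v_++\beta_j^-v_- .
\]

\subsection{The initial data}

The data depend on parameters $\q=((\bar a_b),(\bar\beta_j))$, where mirror-image bubbles share the same $\bar a_b$. Bars denote nominal initial values. Start with $\bar\la_0=\bar\delta_0=\e^2$ in case (B), and with $\bar\phi_1=\e$, $\bar\delta_1=\e^2$ in case (G). Then define, recursively,
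\begin{gather*}
\bar\phi_j=1/\bar\la_{j-1},\qquad\bar\delta_j=\bar\delta_{j-1}^{\,25}\qquad(j>j_0),\\
\bar d_j=\bar\delta_j/\bar\phi_j,\qquad(\bar\la_j,\bar\nu_j)=\bar\phi_j\bar d_j^{\,2}\,(p^*+\bar\beta_jv_+)\qquad(j\ge1).
\end{gather*}
The parameters range over the box $\mathcal P=\{|\bar a_b|\le\bar\al_b^{3/4},\ |\bar\beta_j|\le\eta/2\}$. We set
\begin{equation}\label{data}
u_0=\chi\cdot\Big(\mp\e+\sum_b\iota_b\big(\bar W_b+\bar a_b\YY_b\big)\Big),\qquad\YY_b=\bar\la_b^{-1}\YY\Big(\frac{x-\bar\xi_b}{\bar\la_b}\Big),
\end{equation}
with the upper sign in case (B) and the lower sign in case (G).

\subsection{The trapped regime}

For a bubble of level $j\ge1$ let $D_b=B_{d_j/4}(\xi_b)$, and for level $0$ let $D_b=\R^4$. If $b$ is centred at the origin and $j<k$, we remove the ball $B_{2d_{j+1}}$ from $D_b$. For $j\ge1$ let $\Omega_j$ be the set of points with $|x|\le\la_{j-1}$ whose distance from the three centres of level $j$ is at least $d_j/10$. For $j=1$ in case (G), the restriction $|x|\le\la_{j-1}$ is omitted.

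\begin{definition}\rm
The pair $(\q,t_1)\in\mathcal P\times[0,\infty)$ is \emph{trapped} if the solution exists on $[0,t_1]$, has continuous modulation parameters starting near the nominal ones, and satisfies on $[0,t_1]$:
\begin{enumerate}
\item[(T1)] $\|\iota_bu-W_b\|_{L^4(D_b)}+\|\nabla(\iota_bu-W_b)\|_{L^2(D_b)}\le\al_b^{1/2}$ for every $b$;
\item[(T2)] $|u|\le400\,\phi_j$ on $\Omega_j$, for $j\ge1$;
\item[(T3)] $|\beta_j^\pm|\le\eta$ for $j\ge1$;
\item[(T4)] $\delta_j\le\delta_{j-1}^{20}$ for $j>j_0$;
\item[(T5)] $\displaystyle\Big|\log\frac{d_j(t)}{d_j(s)}+\frac{45}{32}\int_s^t\phi_j^2\Big|\le\eta\Big(1+\int_s^t\phi_j^2\Big)$ for $s\le t$ and $j\ge1$.
\end{enumerate}
It is \emph{strictly trapped} if all these inequalities are strict and $\q$ is interior to $\mathcal P$. We put
\[
\Psi(\q,t_1)=\big((a_b(t_1)),(\beta_j^+(t_1))\big).
\]
\end{definition}

By symmetry, the modulated centres of level $j$ are $0$ and $\pm d_je_1$. By (T3) both components of $p_j$ lie in $[\frac1{20},\frac18]$. By (T4) and (T5), every $\delta_j$ is $o(1)$.

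The data \eqref{data} satisfy these conditions. Indeed, let $b$ have level $j\ge1$. On $D_b$, the terms of lower level and the other bubbles of level $j$ are $O(\phi_j)$, with gradient $O(\phi_j/d_j)$. The higher levels contribute $O(\delta_{j+1})$ to the norm in (T1). At level $0$ the additional terms are the radiation $-\e\chi$ and the truncation of the tail. Hence, for every $b$,
\begin{equation}\label{init1}
\iota_bu_0=\bar W_b+\bar a_b\YY_b+O(\al_b)\quad\text{in the norm of (T1)}.
\end{equation}
By \eqref{YY}, the modulation parameters at $t=0$ differ from the nominal ones by relative errors $O(\al_b)$, and
\begin{equation}\label{init2}
a_b(0)=\bar a_b+O(\al_b),\qquad\beta_j^+(0)=\bar\beta_j+o(1),\qquad\beta_j^-(0)=o(1).
\end{equation}
On $\Omega_j$ each bubble of level $j$ is at most $100\phi_j$, so $|u_0|\le302\phi_j$ there. Thus (T1)--(T5) hold strictly at $t=0$ for every $\q\in\mathcal P$.

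The heart of the paper is the following statement.

\begin{proposition}\label{main}
Let $\e$ be small enough. Let $(\q,t_1)$ be trapped, with $t_1\le1$ in case (B), and let $\Psi(\q,t_1)=0$. Then $(\q,t_1)$ is strictly trapped. In case (B), moreover, $t_1<1$.
\end{proposition}

Until the end of Section \ref{triple}, $(\q,t_1)$ satisfies the hypotheses of this proposition.

\subsection{Natural units}

By \eqref{mod} and (T1),
\begin{equation}\label{slow}
|\phi_j'|\le o(1)\,\phi_j^3\qquad(j>j_0).
\end{equation}
To study level $j\ge1$ near a time $t_*\in[0,t_1]$, we multiply $u$ by $(-1)^j$, rescale so that $d_j(t_*)=1$, and drop the index $j$. In these \emph{natural units} we put
\[
\al=\delta_j(t_*)=\phi(t_*),\qquad\LL=\log(1/\al),\qquad J_r=\{t\in[0,t_1]:|t-t_*|\le r\LL^2\},\qquad J=J_1 .
\]
On $J_3$ we have $\phi=\al(1+o(1))$. For $j>j_0$ this follows from \eqref{slow}. For $j=1$ in case (G) it follows from $d_1^2\LL^2=o(1+t_*)$ in the original units, where $d_1$ is comparable to $\e$. By (T3) and (T5), on $J_3$ we also have $|d-1|\le2\eta$, and the three scales are comparable to $\al$. For level $0$ we keep the original units, and put $\al=\e$ and $J=J_r=[0,t_1]$.

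To avoid a separate discussion of small times, we freeze $u$ and all parameters at their initial values for $t<0$. We write
\[
u_t-\Delta u=S,\qquad S=u^3\ \ (t>0),\qquad S=-\Delta u_0\ \ (t<0).
\]
Formula \eqref{data} shows that in natural units at time $0$, for the bubbles $b$ of level $j\ge1$,
\begin{equation}\label{S0}
\|\Delta u_0+W_b^3\|_{L^1(B_{1/20}(\xi_b))}=o(\al),\qquad|\Delta u_0|\lesssim\al^3\ \text{ outside these three balls}.
\end{equation}
The second bound holds for $|x|\le3\la_{j-1}$ if $j>j_0$, and for $|x|\le10$ otherwise. Now (T2) and interior estimates give, on $J_3$,
\begin{equation}\label{ann}
|u|+|\nabla u|\lesssim\al\qquad\text{where $|x|\le5$ and $\min_b|x-\xi_b|\ge\tfrac18$}.
\end{equation}

\section{Energy near one bubble}\label{single}

Fix a bubble $b$ of level $j$, work in its natural units, and write $\la,\xi,W,a$ for $\la_b,\xi_b,W_b,a_b$. Put
\[
w=\chi_{1/4}(\cdot-\xi(t_*))\,u\quad(j\ge1),\qquad w=u\quad(j=0).
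\]
Then
\begin{equation}\label{weq}
w_t=\Delta w+w^3+F .
\end{equation}
For $j=0$ we have $F=0$. For $j\ge1$, $F$ is supported in $\frac14\le|x-\xi(t_*)|\le\frac3{10}$, and $|F|\lesssim\al$ by \eqref{ann}.

\subsection{Removing the higher levels}

Let $\varsigma=\min(\al,\la)^{10}$. If $b$ is centred at the origin and $j<k$, put
\[
d_+=d_{j+1},\qquad \tilde w=(1-\chi_{3d_+})w,\qquad n_b=3(k-j).
\]
Otherwise put $\tilde w=w$ and $n_b=0$, and ignore all terms involving $d_+$.

By (T4), $(d_+/\la)^{1/2}\lesssim\varsigma$. By \eqref{ann} at level $j+1$, we have $|u|+d_+|\nabla u|\lesssim1/\la$ for $2d_+\le|x|\le4d_+$. The ball $B_{4d_+}$ is the union of the sets $D_{b'}$ of higher level and of regions to which \eqref{ann} applies at some higher level. Hence (T1) gives
\begin{equation}\label{hole}
\int_{B_{4d_+}}e(u)=n_bE(W)+O(\varsigma),\qquad\|u\|_{L^4(B_{4d_+})}\lesssim1,\qquad\int_{B_{4d_+}}|u|^3\lesssim d_+ .
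\end{equation}

Define
\[
g=\tilde w-W,\qquad N=3Wg^2+g^3,\qquad\EE=E(w)-(n_b+1)E(W).
\]
The function $g$ is orthogonal, and $\|g\|\lesssim\al^{1/2}$ by (T1) and \eqref{ann}. The preceding bounds give
\begin{equation}\label{Eexp}
\EE=\tfrac12\langle-Lg,g\rangle+O(\|g\|^3+\varsigma),
\end{equation}
and, at each fixed time,
\begin{equation}\label{geq}
Lg=f+R-N,\qquad|f|\le|w_t-F|,\qquad\|R\|_{4/3}\lesssim\varsigma .
\end{equation}
Here $f=(1-\chi_{3d_+})(w_t-F)$. The term $R$ comes from the cut-off $\chi_{3d_+}$; it is supported in $B_{4d_+}$ and is $O(\la^{-1}d_+^{-2})$.

\subsection{The error and the dissipation}

\begin{lemma}\label{energy}
For $t\in J$ and every interval $I\subset J$,
\[
\|g(t)\|\lesssim\al,\qquad|\EE(t)|\lesssim\al^2,\qquad\int_I\|w_t\|_2^2\,dt\lesssim\al^2(1+|I|).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the endpoints.} By \eqref{Eexp} and \eqref{coer},
\begin{equation}\label{gE}
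c\|g\|^2\le\EE+Ca^2+C\varsigma .
\end{equation}
The same holds with $\hat a=\la^{-3}\int gY(y/\la)$ in place of $a$. Since $a(t_1)=0$, we get $\EE(t_1)\ge-C\varsigma$ if $t_1\in J_3$. If $0\in J_3$, then \eqref{init1} and \eqref{YY} give
\[
\EE(0)\le-c\bar a_b^2+C\al|\bar a_b|+C\al^2\le C\al^2 .
\]

\emph{Step 2: the dissipation.} For $j=0$, \eqref{diss} and Step 1 give $|\EE|\lesssim\al^2$ and $\int_0^{t_1}\|w_t\|_2^2\lesssim\al^2$.

Let $j\ge1$. Then $f$ is supported in a unit ball, so \eqref{inv} and \eqref{geq} give $\|g\|\lesssim\|w_t\|_2+\al+\|g\|^2$. Hence $|\EE|\lesssim\|w_t\|_2^2+\al^2$. By \eqref{weq},
\begin{equation}\label{Eprime}
\EE'=-\|w_t\|_2^2+\int Fw_t\le-\tfrac12\|w_t\|_2^2+C\al^2\le-c|\EE|+C\al^2 .
\end{equation}
Let $J_3=[t_-,t_+]$. Integrate $\EE'\le-c\EE+C\al^2$ from $t_-$, and $\EE'\le c\EE+C\al^2$ up to $t_+$. This gives
\[
e^{-c(t_+-t)}\EE(t_+)-C\al^2\le\EE(t)\le e^{-c(t-t_-)}\EE(t_-)+C\al^2 .
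\]
Take $t\in J_2$. If $t_-=0$, Step 1 bounds the right side by $C\al^2$. Otherwise $t-t_-\ge\LL^2$, and the exponential is smaller than $\al^2$. The left side is treated in the same way. Thus $|\EE|\lesssim\al^2$ on $J_2$, and \eqref{Eprime} gives the bound on the dissipation for $I\subset J_2$.

\emph{Step 3: the unstable coordinate.} Let $t\in J$ and $I=[t,t+\la(t)^2]\cap[0,t_1]$. On $I$ the scale is constant up to a factor $1+o(1)$, by \eqref{mod}. Also $|a'|\lesssim\|w_t\|_2/\la$, so $a$ varies by $O(\al)$ on $I$. If $t_1\in I$, it follows that $|a(t)|\lesssim\al$.

Otherwise there is $s\in I$ with $\la\|w_t(s)\|_2\lesssim\al$. At that time, test \eqref{geq} against $\la^{-1}Y(y/\la)$. This gives
\[
\mu|\hat a|\lesssim\la\|f\|_2+\varsigma+\|g\|^2\lesssim\al+\|g\|^2 .
\]
The version of \eqref{gE} with $\hat a$ now gives $\|g(s)\|\lesssim\al$. Hence $|a(s)|\lesssim\al$, and again $|a(t)|\lesssim\al$. Finally \eqref{gE} gives $\|g(t)\|\lesssim\al$.
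\end{proof}

By \eqref{mod} and Lemma \ref{energy}, $d=1+o(1)$ on $J$ if $j\ge1$. If $j=0$, then $\la_0\lesssim\e$ on $[0,t_1]$.

\subsection{The law for the scale}

Define the radial function $\omega$ by
\begin{equation}\label{omega}
\Delta(\kappa\chi_{1/6}\Gamma)=\omega-\kappa\,\delta_{\rm Dirac} .
\end{equation}
It is smooth, supported in $\frac16\le|y|\le\frac15$, and has integral $\kappa$. Put $\psi=\chi_{1/6}(y)Z$ and
\[
\AAA=\int(w-W)\psi\,dx+\mathcal I(\la),\qquad\mathcal I(\la)=\int_0^\la\!\!\int\chi_{1/6}\,(\partial_sW_{s,0})^2\,dx\,ds .
\]
By \eqref{Z}, $\mathcal I(\la)=4\kappa\la\log(1/\la)+O(\la)$.

\begin{lemma}\label{scale}
On $J$ we have $\AAA=\mathcal I(\la)+\int g\psi+O(\varsigma)=\mathcal I(\la)+O(\al)$. For $s,t\in J$,
\[
\AAA(t)-\AAA(s)=\int_s^t\!\!\int g\,\omega(y)\,dx\,dt'+O(\al^{3/2}).
\]
\end{lemma}

\begin{proof}
Let $\hat g=w-W$ and $\hat N=3W\hat g^2+\hat g^3$. They differ from $g$ and $N$ only in $B_{4d_+}$. The first statement follows from \eqref{hole}, Lemma \ref{energy} and $\|\psi\|_{4/3}\lesssim1$.

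On the support of $\psi$ we have $\hat g_t=L\hat g+\hat N-\la'Z+\xi'\cdot\nabla W$. The term with $\la'Z$ cancels the derivative of $\mathcal I(\la)$, and $\int\psi\nabla W=0$ by symmetry. Therefore
\begin{equation}\label{Aprime}
\AAA'=\int\hat g\,L\psi+\int\hat N\psi+\la'\int\hat g\,\partial_\la\psi-\xi'\cdot\int\hat g\,\nabla\psi .
\end{equation}
The function $L\psi$ is supported in the same annulus as $\omega$, and equals $\omega(y)+O(\la^2)$. We have $\|\partial_\la\psi\|_{4/3}\lesssim1$. If $j\ge1$, then $\|\nabla\psi\|_{4/3}\lesssim\LL$, and if $j=0$, then $\xi'=0$. By \eqref{hole}, replacing $\hat g,\hat N$ with $g,N$ in \eqref{Aprime} costs $O(\al^2(1+\|w_t\|_2))$.

It remains to bound $\int N\psi$. Put $h=\rho^{-1/2}\chi_{1/5}(y)g$ and apply \eqref{inv}, with $s=\frac12$, to $\chi_{1/5}(y)g$. By Hardy's inequality, $\|\rho^{-1/2}v\|_{\dot H^{-1}}\lesssim\|v\|_2$ when $v$ is supported in $|y|\le1$. Also $\|\rho^{-1/2}\chi_{1/5}N\|_{4/3}\lesssim\|g\|\,\|h\|$. So \eqref{geq} gives
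\[
\|h\|\lesssim\|w_t\|_2+\al+\la^{-1/2}\varsigma+\|g\|\,\|h\|,\qquad\text{and hence}\qquad\|h\|\lesssim\|w_t\|_2+\al .
\]
Since $W\lesssim1/\rho$,
\[
\int|N\psi|\lesssim\|h/\rho\|_2^2+\|g\|_4\|h\|_4\|h/\rho\|_2\lesssim\|w_t\|_2^2+\al^2 .
\]
Integrate \eqref{Aprime}, using \eqref{mod} and Lemma \ref{energy}. The total error is $O(\al^2\LL^3)$ if $j\ge1$, and $O(\al^2)$ if $j=0$.
\end{proof}

For $j\ge1$ we have $\log(1/\la)=\LL+O(1)$ on $J$. Lemma \ref{scale} therefore gives
\begin{equation}\label{law}
\la(t)-\la(s)=\frac1{4\kappa\LL}\int_s^t\!\!\int g\,\omega(y)\,dx\,dt'+O(\al/\LL),\qquad s,t\in J .
\end{equation}
In particular, $\la$ varies by $o(\al)$ on time intervals of bounded length.

At level $0$, the lemma shows that the negative radiation forces the bubble to collapse.

\begin{lemma}\label{collapse}
In case (B), $t_1<1$ if $\e$ is small enough.
\end{lemma}

\begin{proof}
Suppose that $t_1=1$ along a sequence $\e\to0$, and apply Lemma \ref{scale} at level $0$. Since $\mathcal I(\la_0(0))=o(\e)$, we get $\mathcal I(\la_0)\lesssim\e$ on $[0,1]$. Hence $\la_0=o(\e)$.

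By Lemma \ref{energy} and \eqref{hole}, the norm of $u^3$ in $L^1+L^{4/3}$ is $O(\la_0+\e^3)=o(\e)$. Also $u_0/\e\to-\chi$ in $L^1$. By Duhamel's formula, for each $t\in[0,1]$,
\[
g(t)/\e\rightharpoonup H(t):=-e^{t\Delta}\chi\quad\text{weakly in }L^4 .
\]
Moreover $\psi\to\kappa\chi_{1/6}\Gamma$ in $L^{4/3}$. Lemma \ref{scale} and \eqref{omega} now give
\[
\lim_{\e\to0}\frac{\mathcal I(\la_0(1))}\e=\int_0^1\!\!\int H\omega-\Big[\int H\,\kappa\chi_{1/6}\Gamma\Big]_{t=0}^{t=1}=\kappa\int_0^1H(t,0)\,dt<0 .
\]
This is impossible, because $\mathcal I\ge0$.
\end{proof}

\section{Motion of a triple}\label{triple}

Throughout this section we fix a level $j\ge1$ and use its natural units at $t_*$. Sums over $b$ run over its three bubbles.

\subsection{The field between the bubbles}

Let $\mathcal B=W_{1/\al,0}$ if $j>j_0$. For $j=1$ in case (G), let $\mathcal B$ be the function $\e\,e^{t_*\Delta}\chi$, expressed in natural units. In both cases $0\le\mathcal B\le\al$, and $\mathcal B=\al(1+o(1))$ on bounded sets.

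\begin{lemma}\label{profile}
At time $t_*$, uniformly on $\Omega_j$,
\begin{equation}\label{prof}
u=-\mathcal B+\sum_b\frac{8\la_b}{|x-\xi_b|^2}+o(\al).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal C(s)$ be the union of the three balls $B_{d(s)/20}(\xi_b(s))$.

\emph{Case 1: $j>j_0$.} Put $\ell=1/\al$. For $s\in[t_*-\ell^2,t_*]$, \eqref{slow} and (T5) show that $\la_{j-1}(s)=\ell(1+o(1))$ and that $d(s)$ is comparable to $1$. We claim that at these times
\begin{equation}\label{source}
\|S-W_b^3\|_{L^1(B_{d/20}(\xi_b))}=o(\al),\qquad|S|\lesssim\al^3\ \text{ on }B_{2\ell}\setminus\mathcal C(s).
\end{equation}
For $s<0$ this is \eqref{S0}. For $s\ge0$, the first bound follows from Lemma \ref{energy}, \eqref{hole} and $\|W_b^2\|_{4/3}\lesssim\al$. The second is (T2) on $\Omega_j$. On the annuli $d/20\le|x-\xi_b|\le d/10$ it follows from Lemmas \ref{energy} and \ref{reg}. On $\la_{j-1}\le|x|\le2\ell$ it follows from (T1) at level $j-1$ and Lemma \ref{reg}, applied on balls whose radius is a small multiple of $\ell$.

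Let
\[
P(t)=\int_{t_*-\ell^2}^te^{(t-s)\Delta}\big(\mathbf 1_{\mathcal C(s)}S(s)\big)\,ds,\qquad v(\tau,z)=\al^{-1}(u+\mathcal B-P)(t_*+\ell^2\tau,\ell z).
\]
By \eqref{source}, $v_\tau-\Delta v$ is bounded on $(-1,0]\times B_2$. By (T1) at level $j-1$ and \eqref{hole}, $\|u+\mathcal B\|_{L^1(B_{2\ell})}=o(\ell^3)$. Also $\|P\|_1\lesssim\al\ell^2$. So $v$ is $o(1)$ in $L^1$ of this cylinder. Interior H\"older estimates show that $v(0,\cdot)=o(1)$ uniformly on $B_{3/2}$. Thus $u=-\mathcal B+P+o(\al)$ on $\Omega_j$ at time $t_*$.

To evaluate $P(t_*)$, fix a large number $\Lambda$. The times $s<t_*-\Lambda$ contribute $O(\al/\Lambda)$. On $[t_*-\Lambda,t_*]$, the centres vary by $o(1)$ and the scales by $o(\al)$, by \eqref{law}. There the set $\mathcal C(s)$ stays at distance at least $1/25$ from $\Omega_j$. By \eqref{source}, these times contribute
\[
\sum_b\kappa\la_b\int_0^\Lambda K_s(x-\xi_b)\,ds+o(\al)=\sum_b\frac{8\la_b}{|x-\xi_b|^2}+O(\al/\Lambda)+o(\al).
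\]
Let $\e\to0$ and then $\Lambda\to\infty$.

\emph{Case 2: $j=1$ in case (G).} We return to the original units, keeping the change of sign. Here $d$ is comparable to $\e$ at all times. As in Case 1, the first bound in \eqref{source} holds in the natural units at each time. So $\|S\|_{L^1(\mathcal C)}\lesssim\phi\,d^2$. For $t\ge0$ we also have $|u|\lesssim\phi$ outside $\mathcal C$. Hence $\frac d{dt}\|u\|_1\lesssim\phi\,d^2+\phi^2\|u\|_1$, and so
\begin{equation}\label{L1}
\|u(t)\|_1\lesssim\e .
\end{equation}

Put $z=u+\e\,e^{\max(t,0)\Delta}\chi$ and $S'=z_t-\Delta z$. Then $S'=S$ on $\mathcal C$. Outside $\mathcal C$, the norm of $S'$ in $L^1\cap L^\infty$ is $O(\e^3(2+t)^{-4})$ for $t\ge-1$. For $t>0$ this follows from \eqref{L1}, and for $t<0$ from \eqref{data}. Also $\|z(-1)\|_1\lesssim\e^3$. Duhamel's formula from time $-1$ gives
\[
z(t_*)=\int_{-1}^{t_*}e^{(t_*-s)\Delta}\big(\mathbf 1_{\mathcal C(s)}S(s)\big)\,ds+O\big(\e^2\phi(t_*)\big).
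\]
The times $s<t_*-\Lambda d^2$ contribute at most
\[
C\int_{-1}^{t_*-\Lambda d^2}\frac{\phi(s)\,d^2}{(t_*-s)^2}\,ds\lesssim\phi(t_*)\,(\Lambda^{-1}+d^2).
\]
The remaining times are treated as in Case 1.
\end{proof}

The time $t_*$ was arbitrary. So \eqref{prof} holds at every $t\in J$, with $\mathcal B$ replaced by $\al$ when $|x|\le5$. It also holds for frozen negative times, by \eqref{data}. Let $A$ be the set of points with $|x|\le4$ whose distance from the centres at time $t_*$ is at least $1/7$. Near $A$, the main term of \eqref{prof} is harmonic and varies by $o(\al)$ in unit time, while $S=o(\al)$. Interior estimates therefore give, on $J$,
\begin{equation}\label{profC1}
u=-\al+\sum_b\frac{8\la_b}{|x-\xi_b|^2}+o(\al)\ \text{ in }C^1(A),\qquad\int_I\!\int_Au_t^2=o(\al^2)(1+|I|).
\end{equation}

\subsection{Balance of the scales}

\begin{lemma}\label{balance}
We have $\beta^\pm(t_*)=o(1)$.
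\end{lemma}

\begin{proof}
On the support of $\omega(x-\xi_b)$, \eqref{profC1} shows that $g=u-W_b$ equals, up to $o(\al)$,
\[
-\al+\sum_{b'\ne b}\frac{8\la_{b'}}{|x-\xi_{b'}|^2}.
\]
This function is harmonic on $B_{1/2}(\xi_b)$. Its value at $\xi_b$ is $\al(-1+16p^{(2)})+o(\al)$ for the middle bubble, and $\al(-1+8p^{(1)}+2p^{(2)})+o(\al)$ for an outer bubble. Here $p^{(1)},p^{(2)}$ are the components of $p$. By the mean value property, \eqref{law} becomes
\[
p(t)-p(t_*)=\frac1{4\LL}\int_{t_*}^tM(p-p^*)\,dt'+o(1)\Big(1+\frac{|t-t_*|}\LL\Big).
\]
Fix $\Lambda$ and put $\tau=(t-t_*)/(4\LL)$. For $t\in[0,t_1]$ with $|\tau|\le\Lambda$, Gronwall's inequality gives
\[
\beta^\pm(t)=e^{m_\pm\tau}\beta^\pm(t_*)+o(1).
\]
For $\beta^+$, take the largest allowed $t$. Either $\tau=\Lambda$, where $|\beta^+|\le\eta$, or $t=t_1$, where $\beta^+=0$. Thus $|\beta^+(t_*)|\le\eta e^{-m_+\Lambda}+o(1)$. For $\beta^-$, take the smallest allowed $t$ and use \eqref{init2}. This gives $|\beta^-(t_*)|\le\eta e^{-|m_-|\Lambda}+o(1)$. Since $\Lambda$ is arbitrary, the lemma follows.
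\end{proof}

\subsection{Attraction of the centres}

\begin{lemma}\label{attract}
For $0\le s\le t\le t_1$,
\[
\log\frac{d(t)}{d(s)}=-\Big(\frac{45}{32}+o(1)\Big)\int_s^t\phi^2+o(1).
\]
\end{lemma}

\begin{proof}
Consider the bubble centred at $d\,e_1$, on an interval $I=[t_*,t']\subset[0,t_1]$ of length at most $\LL$. We apply \eqref{stress} with
\[
\Phi=(x_1-1)\,\chi_{1/6}(x-e_1).
\]

First we compute the left side. On the support of $\Phi$ we have $u=W_b+g$, so
\[
\int e(u)\Phi=\int e(W_b)\Phi-\int g\,\nabla W_b\cdot\nabla\Phi+O(\al^2).
\]
The first term equals $E(W)(d-1)+O(\al^2)$, by radial symmetry of $W_b$. The second is $O(\al^2\LL^{3/4})$, because $\|\nabla W_b\|_{L^{4/3}(B_2)}\lesssim\al\LL^{3/4}$. Hence
\begin{equation}\label{centre}
\int e(u)\Phi=E(W)(d-1)+o(\al^2\LL).
\end{equation}

Next we bound the dissipation. The function $F$ is supported in $A$. So the equality in \eqref{Eprime}, the bound $|\EE|\lesssim\al^2$ and \eqref{profC1} give
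\begin{equation}\label{smalldiss}
\int_I\|w_t\|_2^2\lesssim\al^2+o(\al^2)(1+|I|)=o(\al^2\LL).
\end{equation}

Finally we evaluate the last integral in \eqref{stress}. Its integrand is supported in $A$. By \eqref{profC1} and Lemma \ref{balance}, we have $u=\al v+o(\al)$ in $C^1$ there, where
\[
v=\tfrac1{16}\kappa\Gamma(x-e_1)+H,\qquad H=-1+\frac7{8|x|^2}+\frac1{2|x+e_1|^2}.
\]
Mollify $\Gamma$ radially in a tiny ball, which does not change $v$ on the support of $D^2\Phi$. Integration by parts and the mean value property then give
\[
\int\Big(D^2\Phi(\nabla v,\nabla v)-\tfrac12|\nabla v|^2\Delta\Phi\Big)=-\int\Delta v\,\nabla v\cdot\nabla\Phi=\frac\kappa{16}\,\partial_1H(e_1)=-\frac{15}{128}\,\kappa .
\]
The quartic part of $e(u)$ contributes $O(\al^4)$.

Integrate \eqref{stress} over $I$, and use \eqref{centre}, \eqref{smalldiss} and $\kappa=12E(W)$. The result is
\[
d(t')-1=-\tfrac{45}{32}\,\al^2|I|+o(\al^2\LL).
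\]
If $|I|=\LL$, this says that $\log d$ changes on $I$ by $-(\frac{45}{32}+o(1))\int_I\phi^2$, a statement independent of the units. If $|I|<\LL$, both this change and $\int_I\phi^2$ are $o(1)$. Now divide $[s,t]$ into finitely many consecutive intervals, each of length $\LL$ in the natural units at its left endpoint, except possibly the last, and add.
\end{proof}

\subsection{Proof of Proposition \ref{main}}

Lemma \ref{energy} bounds the left side of (T1) by $C\al_b$. On the part $2d_+\le|x|\le4d_+$ of $D_b$, where $\tilde w$ may differ from $w$, we use instead \eqref{ann} at the next level. Together with \eqref{init2}, the same lemma gives $|\bar a_b|\lesssim\al_b(0)$. Lemma \ref{profile} gives $|u|\le302\phi_j$ on $\Omega_j$. Lemma \ref{balance} makes (T3) strict and gives $\bar\beta_j=o(1)$. Lemma \ref{attract} makes (T5) strict.

It remains to check (T4). Let $j>j_0$ and $X=\int_0^t\phi_j^2$. By (T5) and \eqref{slow},
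\[
\delta_j(t)\lesssim\delta_j(0)\,e^{-X},\qquad\la_{j-1}(t)\ge\la_{j-1}(0)\,e^{-o(1)X}.
\]
If $j\ge2$, then $\delta_{j-1}$ is comparable to $\la_{j-1}/d_{j-1}$, and $d_{j-1}(t)\lesssim d_{j-1}(0)$. If $j=1$, then $\delta_0=\min(\e,\la_0)$. In both cases $\delta_{j-1}(t)\gtrsim\delta_{j-1}(0)\,e^{-o(1)X}$. Hence
\[
\delta_j(t)/\delta_{j-1}(t)^{20}\lesssim\bar\delta_{j-1}^{\,5}=o(1).
\]
So the pair is strictly trapped. The last assertion is Lemma \ref{collapse}. \qed

\section{Blow-up and growth}\label{final}

We fix $\e$ small enough. For $T_1>0$, with $T_1=1$ in case (B), let $\mathcal Z(T_1)$ be the set of trapped pairs $(\q,t_1)$ with $t_1\le T_1$ and $\Psi(\q,t_1)=0$.

\begin{lemma}\label{degree}
\begin{enumerate}
\item Consider a sequence in $\mathcal Z(T_1)$. In case (B), assume that $\min_{[0,t_1]}\la_0$ is bounded away from zero along it. Then a subsequence converges to a point of $\mathcal Z(T_1)$.
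\item If $\mathcal Z(T_1)$ is compact, it contains a point with $t_1=T_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $\phi_1$ is bounded above and below on $[0,t_1]$, uniformly along the sequence. By (T3), (T5) and induction on $j$, so are all scales and distances. The sets $D_b$ and $\Omega_j$ cover $\R^4$. By (T1) and (T2), there is therefore $r>0$ such that $\|u(t)\|_{L^4(B_r(x))}\le\sigma_0$ for all $x$ and $t$. Lemma \ref{reg} bounds the solutions uniformly. By \eqref{mod}, the modulation parameters are uniformly Lipschitz. After extraction of a subsequence, continuous dependence lets us pass to the limit in (T1)--(T5) and in $\Psi=0$.

(2) The strictly trapped pairs with $t_1\le T_1$ form a relatively open subset $\mathcal O$ of $\mathcal P\times[0,T_1]$, on which $\Psi$ is continuous. By Proposition \ref{main}, the zero set of $\Psi$ in $\mathcal O$ is $\mathcal Z(T_1)$. If this set is compact, the Brouwer degree of $\Psi(\cdot,t_1)$ on the slice of $\mathcal O$ at $t_1$ is independent of $t_1$. The slice at $t_1=0$ is the interior of $\mathcal P$. By \eqref{init2}, each component of $\Psi(\cdot,0)$ has the sign of the corresponding coordinate on the two corresponding faces of $\mathcal P$. So the degree is $1$, and $\Psi(\cdot,T_1)$ has a zero.
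\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Proposition \ref{main}, $\mathcal Z(1)$ contains no point with $t_1=1$. By Lemma \ref{degree} it is not compact, and so it contains a sequence $(\q^n,t_1^n)$ along which $\min\la_0\to0$. We may assume that $\q^n\to\q$ and $t_1^n\to\bar t\le1$. Let $u$ be the solution with parameter $\q$, and let $T$ be its maximal existence time.

Condition (T1) implies $\|u(t)\|_\infty\gtrsim1/\la_b(t)$ for every trapped solution and every $b$. If $T>\bar t$, continuous dependence would bound the approximating solutions uniformly on $[0,t_1^n]$, contradicting $\min\la_0\to0$. So $T\le\bar t$. Passing to the limit on compact subintervals, we find that $u$ satisfies (T1)--(T5) and \eqref{ann} on $[0,T)$, and that $\int_0^T\|u_t\|_2^2\lesssim\e^2$. Conditions (T1), (T4) and \eqref{ann} give \eqref{decB}.

If $\la_0$ were bounded below, $u$ would be bounded, as in Lemma \ref{degree}. So $\liminf_{t\to T}\la_0=0$. Since $\la_0'\in L^2(0,T)$ by \eqref{mod}, it follows that
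\[
\la_0(t)\le\int_t^T|\la_0'|=o(\sqrt{T-t})\qquad\text{as }t\to T .
\]

Write $\tau=T-t$. By (T3) and (T5),
\begin{equation}\label{iter}
\frac1{\la_j(t)}\ge\frac1{d_j(t)}\ge\exp\Big(\int_0^t\frac{ds}{\la_{j-1}(s)^2}\Big).
\end{equation}
For $j=1$ the integral exceeds any multiple of $|\log\tau|$ as $\tau\to0$. So $1/\la_1\ge\tau^{-N}$ near $T$, for every $N$. Suppose inductively that $1/\la_{j-1}\ge f_N(\tau):=\exp_{j-2}(\tau^{-N})$ near $T$, for every $N\ge1$. Restricting the integral in \eqref{iter} to $[t-\tau,t]$, we get, for small $\tau$,
\[
\log(1/\la_j)\ge\tau f_{N+1}(2\tau)^2\ge\tau f_N(\tau)^2\ge f_N(\tau).
\]
Thus $1/\la_k\ge\exp_{k-1}(\tau^{-N})$ near $T$ for every $N$, and \eqref{rateB} follows. Finally, all the integrals $\int_0^t\phi_j^2$ diverge as $t\to T$. So (T3) and (T5) give the bounds on the ratios \eqref{ratios}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmG}]
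By Lemma \ref{degree}, for every integer $n$ there is a trapped zero $(\q^n,n)$. Let $\q$ be a limit point of $(\q^n)$. As in that lemma, the corresponding solutions are uniformly bounded on every bounded time interval. So the solution $u$ with parameter $\q$ is global. It satisfies (T1)--(T5), \eqref{ann} and \eqref{L1} at all times.

In the ball $B_{2d_1}$, (T1) and \eqref{ann} show that the gradient of the difference in \eqref{decG} is $o(1)$ in $L^2$, and that $\int_{B_{2d_1}}e(u)=3kE(W)+o(1)$. Outside this ball, $\int u^4\lesssim\phi_1^3\|u\|_1=o(1)$. Since $E(u(t))\le E(u_0)=3kE(W)+o(1)$, the gradient of $u$ is $o(1)$ in $L^2$ outside the ball. This proves \eqref{decG}.

Since $\int_0^\infty\phi_1^2<\infty$, (T5) keeps $d_1$ between two positive constants. By (T3), $\la_1$ and $\nu_1$ are then comparable to $(1+t)^{-2}$. This proves the theorem for $k=1$. For $j\ge2$, \eqref{iter} still holds. It gives $1/\la_2\ge\exp(t^4)$ for large $t$. Restricting the integral to $[t-1,t]$, we obtain by induction that $1/\la_j\ge\exp_{j-1}((t-j)^4)$ for large $t$. The lower bound on $\|u(t)\|_\infty$ follows, and (T3) and (T5) again give the bounds on the ratios \eqref{ratios}.
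\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{A1} S. Aryan, \emph{Soliton resolution for the energy-critical nonlinear heat equation in the radial case}, arXiv:2405.06005.

\bibitem{A2} S. Aryan, \emph{Continuous-in-time bubbling for the energy-critical heat flow}, arXiv:2512.18840.

\bibitem{BOS} F. Bethuel, G. Orlandi, D. Smets, \emph{Collisions and phase-vortex interactions in dissipative Ginzburg--Landau dynamics}, Duke Math. J. 130 (2005).

\bibitem{BK} J. Bricmont, A. Kupiainen, \emph{Universality in blow-up for nonlinear heat equations}, Nonlinearity 7 (1994).

\bibitem{CMR} C. Collot, F. Merle, P. Rapha\"el, \emph{Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions}, Comm. Math. Phys. 352 (2017).

\bibitem{CDM} C. Cort\'azar, M. del Pino, M. Musso, \emph{Green's function and infinite-time bubbling in the critical nonlinear heat equation}, J. Eur. Math. Soc. 22 (2020).

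\bibitem{DMW} M. del Pino, M. Musso, J. Wei, \emph{Existence and stability of infinite time bubble towers in the energy critical heat equation}, Anal. PDE 14 (2021).

\bibitem{DMWZ} M. del Pino, M. Musso, J. Wei, Y. Zhou, \emph{Type II finite time blow-up for the energy critical heat equation in $\R^4$}, Discrete Contin. Dyn. Syst. 40 (2020).

\bibitem{DM} T. Duyckaerts, F. Merle, \emph{Dynamic of threshold solutions for energy-critical NLS}, Geom. Funct. Anal. 18 (2009).

\bibitem{FK} M. Fila, J. R. King, \emph{Grow up and slow decay in the critical Sobolev case}, Netw. Heterog. Media 7 (2012).

\bibitem{FHV} S. Filippas, M. A. Herrero, J. J. L. Vel\'azquez, \emph{Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity}, Proc. R. Soc. Lond. A 456 (2000).

\bibitem{GR} S. Gustafson, D. Roxanas, \emph{Global, decaying solutions of a focusing energy-critical heat equation in $\R^4$}, arXiv:1707.07644.

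\bibitem{JK} U. Jeong, T. Kim, \emph{Classification for the $2$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension $6$}, arXiv:2609.27683.

\bibitem{KM1} K. Kim, F. Merle, \emph{On classification of global dynamics for energy-critical equivariant harmonic map heat flow and radial nonlinear heat equation}, Comm. Pure Appl. Math. 78 (2025).

\bibitem{KM2} K. Kim, F. Merle, \emph{Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation}, arXiv:2601.12517.

\bibitem{Kim} T. Kim, \emph{No bubble trees for the $1$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions}, arXiv:2608.22447.

\bibitem{LSW} T. Li, L. Sun, S. Wang, \emph{A slow blow up solution for the four dimensional energy critical semi linear heat equation}, arXiv:2204.11201.

\bibitem{MZ} F. Merle, H. Zaag, \emph{Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$}, Duke Math. J. 86 (1997).

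\bibitem{QS} P. Quittner, Ph. Souplet, \emph{Superlinear Parabolic Problems}, 2nd ed., Birkh\"auser, 2019.

\bibitem{RS} P. Rapha\"el, R. Schweyer, \emph{Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{Rey} O. Rey, \emph{The role of the Green's function in a non-linear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990).

\bibitem{Sc} R. Schweyer, \emph{Type II blow-up for the four dimensional energy critical semi linear heat equation}, J. Funct. Anal. 263 (2012).

\bibitem{WW} K. Wang, J. Wei, \emph{Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation}, arXiv:2101.07186.

\bibitem{WZZ} J. Wei, Q. Zhang, Y. Zhou, \emph{On Fila--King conjecture in dimension four}, arXiv:2210.04352.

\end{thebibliography}

\end{document}
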